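# Infinitely many disjoint Lagrangian spheres in a Liouville domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact Liouville domains which contain an infinite family of pairwise disjoint Lagrangian spheres. Such domains exist in dimension $2n$ for every $n\ge 511$ with $n\equiv -1 \pmod{128}$. The spheres are small perturbations of immersed spheres which all have the same image, a branched Lagrangian. As an application, the symplectic mapping class group of a Liouville manifold of finite type can contain a free abelian group of infinite rank.

## Introduction

The problem of bounding families of pairwise disjoint Lagrangian spheres is the symplectic counterpart of bounding the number of nodes in a degeneration of an algebraic variety. In dimension $2n$ with $n$ even, a Lagrangian sphere has self-intersection $\pm2$, so the middle Betti number is a bound. For odd $n$ this argument gives nothing, and the known bounds come from Floer theory. Entov and Polterovich [EP09] obtained bounds from semisimplicity of quantum cohomology. Seidel, who discusses the general problem in [Sei14], proved that there is a bound in every Liouville manifold of finite type with $n>1$ and $c_1=0$ whose symplectic cohomology contains a dilation [Sei14, Theorem 1.4]. Li [Li19] obtained related restrictions from cyclic dilations.

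In the opposite direction, infinite families of disjoint, Hamiltonian isotopic tori were found in [BS24], [Sch24] and [BK25]. The work closest to ours is that of Keating, Smith and Wemyss, who constructed infinitely many disjoint Lagrangian spheres in a non-exact deformation of a conifold smoothing and in a closed symplectic six-manifold [KSW26, Section 6]. Their spheres are kept apart by an irrational flux, and the symplectic forms are not exact. We show that infinite families also exist in compact exact symplectic manifolds with convex boundary.

We start from a sequence of larger and larger spheres made of finitely many local patterns, and we fold all of them onto one compact branched Lagrangian. The proof then has two ingredients:

1. A criterion for a branched Lagrangian to have a Liouville neighborhood.
2. A single function on the disjoint union of the spheres whose differential separates all the sheets at once.

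No holomorphic curves are used in the construction. The paper is organized as follows.

**Branched graphs.** In Section 1 we define branched graphs. Roughly, a branched graph is a Lagrangian branched manifold, in the spirit of [Wil74], carrying a possibly infinite union $L$ of closed manifolds. Its sheets are graphs of the differential of a function $F$ on $L$, and the difference of two sheets is homogeneous with respect to a fixed vector field wherever they meet.

**Theorem A.** *If a branched graph admits a separating function, then the components of $L$ embed as pairwise disjoint Lagrangians in one Liouville domain with $2c_1=0$.*

The domain is a thickening of a singular Lagrangian. For thickenings of arboreal Lagrangians, see [AGEN20].

**A family of discs.** Section 2 contains the two-dimensional part of the construction. We consider mapping tori of the identity of an interval with unbounded return times, and fold them onto a torus with one annulus attached. We then find a perturbation for which the distance between two sheets has no critical point.

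**Lagrangian spheres.** In Section 3 we insert several copies of this model into a sphere, somewhat like the plugs of [Wil66]. They are placed by means of the open books of the quadrics $\sum z_\nu^2$, through an induction borrowed from Lawson's foliations of spheres [Law71].

**Theorem B.** *Let $n\ge511$ with $n\equiv-1\pmod{128}$. There is a Liouville domain $X$ of dimension $2n$, with $2c_1(X)=0$, which contains infinitely many pairwise disjoint embedded Lagrangian submanifolds diffeomorphic to $S^n$.*

*Remarks.*

1. Such a family is necessarily countable, because two $C^1$-close Lagrangian spheres intersect. See [BCC26] for the question of uncountable packings.
2. The condition on $n$ comes from the vector fields on spheres used in Lemma 3.2. We make no claim for other odd $n$, and we do not prove that $X$ is Weinstein.

**Corollary.** *The group $\pi_0\,\mathrm{Symp}_c(\widehat X)$ of the completion of $X$ contains $\bigoplus_{\mathbf N}\mathbf Z$.*

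## 1. Branched graphs

### 1.1. Definitions and main result

**Definition 1.1.** A vector field $Z$ is *slow* on a compact set if there is a Riemannian metric $m$ with $\mathcal L_Zm<2m$ on that set. Equivalently, $\langle\nabla_\xi Z,\xi\rangle<|\xi|^2$ for $\xi\neq0$.

Let $B$ be a Riemannian manifold, not necessarily Hausdorff. Let $L$ be a countable disjoint union of closed manifolds, $L_*$ one of them, and $\pi:L\to B$ a local diffeomorphism. We give $L$ the pullback metric. If $\pi(p)=\pi(p')$, there is a unique germ $\gamma:(L,p)\to(L,p')$ with $\pi\circ\gamma=\pi$. For a function $f$ on $L$ we write
$$\Delta f=f-f\circ\gamma .$$

**Definition 1.2.** A *branched graph* consists of the data above, a vector field $Z$ on $B$, a function $F:L\to\mathbf R$, and an equivalence relation $\mathcal R$ on $L$ contained in
$$\mathcal D=\{(p,p')\mid \pi(p)=\pi(p'),\ d_p\Delta F=0\},$$
such that:

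1. $\mathcal R$ is closed in $L\times L$ and open in $\mathcal D$;
2. if $(p,p')\in\mathcal R$, then $Z\Delta F=\Delta F$ near $p$;
3. the lift of $Z$ to $L_*$ is slow, for some metric on $L_*$;
4. for some $r_0>0$, the map $\pi$ is injective on every ball of radius $r_0$ in $L$, and every such ball has a smooth map $a$ to $L_*$ with $\pi\circ a=\pi$, $F\circ a=F$ and $(p,a(p))\in\mathcal R$ for all $p$.

By (1) and (4), the germs $\gamma$ of the pairs in $\mathcal R$ are defined on balls of a uniform radius.

**Definition 1.3.** A function $f:L\to\mathbf R$ is *separating* if $|df|$ is bounded and there is $\varepsilon_0>0$ with the following property. For $0<\varepsilon<\varepsilon_0$ and $(p,p')\in\mathcal R$ with $p\ne p'$, the function $\Delta(F+\varepsilon f)$ has no critical point within distance $\varepsilon_0$ of $p$.

**Theorem 1.4** (Theorem A). *If a branched graph has a separating function, there are a Liouville domain $X$ with $2c_1(X)=0$ and an injective Lagrangian immersion $L\to X$.*

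### 1.2. The Liouville domain

The quotient $\Lambda=L_*/\mathcal R$ is compact and metrizable. By (1), the map $j:\Lambda\to T^*B$ given by $[p]\mapsto\pi_*d_pF$ is locally injective.

**Lemma 1.5.** *There are a Hausdorff manifold $M\supset\Lambda$ and a local diffeomorphism $M\to T^*B$ extending $j$.*

*Proof.* Cover $\Lambda$ by finitely many compact sets $\Lambda_i$, and call two indices adjacent if their sets meet. Take the sets so small that, whenever $i'$ is adjacent to $i$ and $i''$, the map $j$ sends $\Lambda_i\cup\Lambda_{i'}\cup\Lambda_{i''}$ injectively into a Hausdorff open set. Choose open sets $O_i\supset j(\Lambda_i)$ such that, for each such triple, $O_i\cup O_{i'}\cup O_{i''}$ is Hausdorff, and $O_i\cap O_{i''}=\emptyset$ unless $i$ and $i''$ are adjacent.

Glue $O_i$ to $O_{i'}$ along their intersection whenever $i,i'$ are adjacent. By our choice this identification is transitive. In the resulting manifold $M$, two charts are either disjoint or have a Hausdorff union. Hence $M$ is Hausdorff, and $\Lambda$ embeds in it. ∎

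We pull back the symplectic form to $M$. The vertical distribution of $T^*B$ gives a Lagrangian plane field, so $2c_1(M)=0$.

By (4), every $p\in L$ has a class $[p]\in\Lambda$. For small $\alpha\in T_p^*L$, lift the path $t\mapsto\pi_*(d_pF+t\alpha)$, $0\le t\le1$, to $M$ starting at $[p]$, and let $\iota(\alpha)$ be its endpoint. By (4) and compactness of $L_*$, this defines a local symplectomorphism $\iota$ on a disc bundle of constant radius in $T^*L$.

**Lemma 1.6.** *There is a Liouville domain $X\subset M$ containing $\Lambda$ in its interior.*

*Proof.* On $T^*L_*$, let $Y$ be the sum of the fiberwise radial vector field and the cotangent lift of $Z$. It is a Liouville vector field. For the metric of (3) we have
$$Y|\alpha|^2=2|\alpha|^2-2\langle\nabla_{\alpha^\sharp}Z,\alpha^\sharp\rangle>0\qquad(\alpha\ne0).$$

Let $D\subset T^*L_*$ be a closed disc bundle of small radius. By compactness, two points near $D$ with the same image under $\iota$ lie over a pair close to $\mathcal R$. Their neighborhoods are then identified by $\alpha\mapsto\gamma_*(\alpha+d\Delta F)$. Translation by $d\Delta F$ preserves $Y$ when $Z\Delta F=\Delta F$, so (2) shows that $Y$ descends to a neighborhood of the compact set $A=\iota(D)$. Since $\iota$ is open, the flow satisfies $\phi_{-t}(A)\subset\operatorname{int}A$ for $t>0$.

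Choose a smooth function $\chi\ge0$ which vanishes exactly on $\phi_{-2}(A)$ and equals $1$ outside $\operatorname{int}\phi_{-1}(A)$. Put $\Psi=\int_0^2\chi\circ\phi_{-t}\,dt$ on $A$. Then $\Psi\ge1$ on the frontier of $A$, we have $Y\Psi=\chi$, and $\Psi=0$ wherever $\chi=0$. So $X=\{\Psi\le1/2\}$ is a compact domain along whose boundary $Y$ points outwards. It contains $\Lambda\subset\phi_{-2}(A)$ in its interior. ∎

### 1.3. End of the proof

For small $\varepsilon>0$, the map $p\mapsto\iota(\varepsilon\,d_pf)$ is a Lagrangian immersion $L\to X$. Suppose it has a double point $p_i\ne p_i'$ for a sequence $\varepsilon_i\to0$. Move the balls around $p_i$ and $p_i'$ to $L_*$ by (4). After passing to a subsequence, the images of the two points converge, and the limits have the same class in $\Lambda$. Moving the limits back, we find pairs in $\mathcal R$ whose distance to $(p_i,p_i')$ tends to zero. These pairs consist of distinct points, since $\pi(p_i)=\pi(p_i')$ and $\pi$ is injective on balls of radius $r_0$. Finally $p_i$ is a critical point of the corresponding function $\Delta(F+\varepsilon_if)$. This contradicts Definition 1.3 and proves Theorem 1.4. ∎

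## 2. A family of discs

In this section $g(x)=e^{-1/x}$ for $x>0$, and $g(x)=0$ for $x\le0$. Note that $x^2g'=g$. We will choose small positive constants $\kappa$, $\theta$ and $c_*$, in this order.

### 2.1. Setting

**The surfaces.** For an integer $k\ge4$, put $\ell(s)=s+k+\frac12$ and
$$A_k=\big((-k+\tfrac14,\tfrac14)\times\mathbf R\big)\big/\big((s,t)\sim(s,t+\ell(s)+4)\big).$$
Let $\tau=t-\ell(s)$. The annulus $A_k$ is the union of the *bulk* $\{0\le t\le\ell\}$ and the *seam* $\{0\le\tau\le4\}$. Near the end $\tau=4$ of the seam we use the representative $t=\tau-4$. The vectors $\partial_s,\partial_t$ refer to the coordinates $(s,t)$.

In the coordinates $(\ell,t)$, the region $\{\ell<7/8\}$ does not depend on $k$. Identify it with $\{\frac12<|z|<5\}\subset\mathbf C$, so that $|z|$ is an increasing function of $\ell$ and $\arg z$ increases with $t$. Filling in $\{|z|\le\frac12\}$ gives an open disc $\Sigma_k$. Set $\Sigma=\bigsqcup_{k\ge4}\Sigma_k$.

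**The base.** Let $\mathbf T=\mathbf R^2/\mathbf Z^2$ and $S=(\mathbf R/\mathbf Z)\times(-\frac1{32},4+\frac1{32})$. Glue the two collars of $S$ to $\mathbf T$ by
$$(s,\tau)\mapsto(s,\tau+s+\tfrac12)\quad\text{for }|\tau|<\tfrac1{32},\qquad (s,\tau)\mapsto(s,\tau-4)\quad\text{for }|\tau-4|<\tfrac1{32}.$$
The result is a non-Hausdorff surface $B_0$. Reducing $(s,t)$ modulo $\mathbf Z^2$ on the bulk, and $s$ modulo $\mathbf Z$ on the seam, gives local diffeomorphisms $A_k\to B_0$. They are injective on $\{\ell<7/8\}$.

Divide $\Sigma$ into three parts: $\{|z|\le4\}$, $\{s\ge1/8\}$ and the rest. Identify two points of the first part if they have the same $z$. Identify two points of the second part, or two points of the third, if they have the same image in $B_0$. This relation is open, and the quotient map $\pi:\Sigma\to B$ is a local diffeomorphism onto a non-Hausdorff surface. We extend the flat metric of $\mathbf T$ to $B_0$, pull it back, and extend it over $\{|z|\le\frac12\}$ after a modification in $\{|z|<1\}$.

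**The walls.** Consider the functions
$$x_0=-t,\qquad x_1=\tau,\qquad x_2=s,\qquad x_3=\tfrac78-\ell,\qquad x_4=s+\tfrac14-16t^2,$$
where $x_0$ and $x_4$ are defined for $|t|<\frac14$, and $x_1$ is defined near $\tau=0$. We call $\{x_i=0\}$ the *wall* $i$. The images of the walls in $B_0$ have only transverse double crossings. The pairs of walls whose images cross are $01$, $02$, $03$, $04$, $12$, $13$ and $24$.

For $i=2,3,4$, let $G_i=g(x_i)$. We extend $G_4$ by zero, and extend $G_3$ over $\{|z|\le\frac12\}$ as a positive function of $z$. Let $G_1$ be a function of $\tau$ which equals $g(\tau)$ for $\tau\le1$, is positive for $0<\tau<3$, and vanishes elsewhere on $\Sigma$. Let $G_0(\tau)=G_1(4-\tau)$.

**Definition 2.1.** Two points $p,p'\in\Sigma$ *overlap* if $\pi(p)=\pi(p')$ and $G_i(p)=G_i(p')$ for all $i$.

**Lemma 2.2.**

1. *Overlapping is a closed equivalence relation.*
2. *Let $p,p'$ overlap. If exactly one of them lies on the wall $i$, then $\Delta G_i=\pm g(x_i)$ near $p$. Otherwise $\Delta G_i=0$ near $p$.*
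3. *Every ball of a fixed small radius centered in $\Sigma\setminus\{s>3/16\}$ has an isometry into $\Sigma_4$ taking each point to an overlapping point.*

*Proof.* The function $G_0+G_1$ is positive exactly on the open seam, and $G_0,G_1$ distinguish its two collars. So overlapping points of the annuli either both lie in the bulk and agree in $\mathbf T$, or both lie in the open seam and agree in $S$. Moreover $G_2$ and $G_3$ determine which of the three parts contains a point. This gives (1).

If both points lie in $\{x_2\ge0\}$, they have the same $s$. If both lie in $\{x_3\ge0\}$, they have the same $z$. If both lie in $\{x_4\ge0\}$, they have the same $(s,t)$. This gives (2).

For (3), use integer translations of $s$ and $t$. They are chosen to preserve $\ell$ when the center has $\ell\le5/4$, to preserve $s$ when it has $s\ge-3/4$, and to preserve the position relative to the seam when it is near the seam. ∎

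**The maps $\beta$ and $H$.** Choose a smooth map $\beta:B\to\mathbf C$ as follows. On $\{|z|\le2\}$ it equals $z$. Outside $\{|z|<3\}$ it equals $3e^{2\pi i b(\tau)}$, where $b$ goes from $0$ to $1$ on $1\le\tau\le3$ and is locally constant elsewhere. On $\{2\le|z|\le3\}$ it satisfies $2\le|\beta|\le3$.

Let $\chi$ be a nondecreasing function of $|z|$ which vanishes for $|z|\le2$ and equals $1$ outside $\{|z|<3\}$. Let $h_0(R)\le R^2$ be a smooth function which vanishes for $R\le\frac12$, has positive derivative for $R>\frac12$, and equals $R^2$ for $R\ge1$. Let $\Phi(s)$ vanish for $s\le\frac18$, with $\Phi'>0$ for $s>\frac18$ and $\Phi(\frac3{16})=1$. For $y=(y_0,y_1)\in\mathbf R^8\times\mathbf R^4$ put
$$H=h(|y_0|)+h(|y_1|)+\Phi,\qquad h(R)=(1-\chi)R^2+\chi h_0(R).$$
This is a function on $B\times\mathbf R^{12}$. For fixed $y$ it depends only on $s$. It is nonincreasing in $s$ on $\{|z|\le3\}$, nondecreasing on $\{s\ge\frac18\}$, and constant in between.

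### 2.2. The function $F$ and its contacts

The images of the walls $1$ and $2$ cross at the *corner* $(0,\frac12)\in\mathbf T$. Around it we use the coordinates $x_1=t-s-\frac12$ and $x_2=s$ on the square $|x_1|,|x_2|<\frac1{40}$, and we write $g_i=g(x_i)$. A sheet of $\Sigma$ over this square has *type* $\emptyset$, $1$, $2$ or $12$, according to which of the two walls it contains.

On the quadrant $x_1,x_2>0$ put $\Theta=\log(g_2/g_1)$. Choose an even smooth function $\varphi:\mathbf R\to[0,\pi]$, nonincreasing in $|\Theta|$, such that
$$\varphi^{-1}(\pi)=[-\tfrac12,\tfrac12],\qquad \cos\varphi(\Theta)\le-e^{-|\Theta|}\ \text{ for }|\Theta|\le2,\qquad \varphi(\Theta)=0\ \text{ for }|\Theta|\ge3.$$
Set $\varphi=0$ off the quadrant. Let $K$ be the product of $g_2(e^{i\varphi}-1)$ with a cutoff function supported in the square and equal to $1$ for $|x_1|,|x_2|\le\frac1{50}$. On $\{|\Theta|\le3\}$ the ratio $x_1/x_2$ tends to $1$ at the corner. Hence $K$ is smooth, and its support meets the axes only at the corner. Define
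$$W_0=G_1-G_2,\qquad W_1=G_1+G_2,$$
except that we add $K$ to $W_0$ on the sheets of type $1$, and to $W_1$ on the sheets of type $12$. Near the corner this gives the following values.

| types of the two sheets | $\lvert\Delta W_0\rvert$ | $\lvert\Delta W_1\rvert$ |
|---|---|---|
| $\{\emptyset,2\}$ or $\{1,12\}$ | $g_2$ | $g_2$ |
| $\{\emptyset,12\}$ | $\lvert g_1-g_2\rvert$ | $\lvert g_1+g_2e^{i\varphi}\rvert$ |
| $\{1,2\}$ | $\lvert g_1+g_2e^{i\varphi}\rvert$ | $\lvert g_1-g_2\rvert$ |
| $\{\emptyset,1\}$ | $g_1M(\Theta)$ | $g_1$ |
| $\{2,12\}$ | $g_1$ | $g_1M(\Theta)$ |

Here $M=|1+e^\Theta(e^{i\varphi}-1)|$, which equals $1$ for $|\Theta|\ge3$ and is taken to be $1$ off the quadrant. It is positive, because a zero would require $\varphi=\pi$ and $\Theta=\log2>\frac12$.

Let $I=\{0<x_1=x_2\le\frac1{100}\}$. Choose a function $r\ge0$ with compact support in the open quadrant of the square. We require that near $I$ it is a function of $x_1+x_2$ which vanishes up to $\frac1{100}$, has positive derivative afterwards, and equals $3$ at the end of $I$.

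Write $\mathbf R^8=\mathbf C\oplus\mathbf R^3\oplus\mathbf R^2\oplus\mathbf R$ and $\mathbf R^4=\mathbf C\oplus\mathbf R^2$. On $\Sigma\times\mathbf R^{12}$ define
$$F=\langle V_0,y_0\rangle+\langle V_1,y_1\rangle-r\operatorname{Re}W_0,$$
$$V_0=\chi\cdot\big(W_0,(G_0,G_3,G_4),0,0\big),\qquad V_1=\theta\chi\cdot(W_1,0).$$

A *crossing pair* is a pair of points over the same point of $I$, on sheets of types $\{\emptyset,12\}$ or $\{1,2\}$. Near a crossing pair we have $\varphi=\pi$. If $y_j^1$ denotes the first real coordinate of $y_j$, it follows that
$$\Delta F=\pm\sigma u,\qquad \sigma=g_1-g_2,\qquad u=y_0^1+\theta y_1^1-r. \tag{2.1}$$

**Definition 2.3.** A pair $(p,p')$ is *linked* if it overlaps or is a crossing pair. A *contact* is a triple $(p,p',y)$ with $H(p,y)\le1$, such that either $p,p'$ overlap, or they form a crossing pair and $u=0$.

Contacts define a closed equivalence relation on $\{H\le1\}\subset\Sigma\times\mathbf R^{12}$, and $d\Delta F=0$ at every contact. Since $|y_j|\le1$ on $\{H\le1\}$, the function $u$ does not vanish over the end of $I$.

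### 2.3. The vector field

**Lemma 2.4.** *There is a vector field $Z$ near $\{H\le1\}\subset B\times\mathbf R^{12}$ such that:*

1. *$Z\beta=ZH=0$, and $Z=0$ for $|z|\le3$;*
2. *$Z\Delta F=\Delta F$ near every contact;*
3. *$Z$ is slow on $\{H\le1\}\subset\Sigma_4\times\mathbf R^{12}$, for a metric $m$ which is Euclidean for $|z|\le2$.*

*Proof.* Let $\Gamma$ be the set $\{\sigma=u=0\}$ over $I$. Near $\Gamma$ we first find vector fields $\partial_\sigma,\partial_u$ dual to $d\sigma,du$ and annihilating $H$. For $\partial_\sigma$ take a multiple of $\partial_{x_1}-\partial_{x_2}$. Where $r>0$, take for $\partial_u$ a vector field on the base tangent to the levels of $\sigma$. Where $r<\frac1{10}$, we have $|y_0^1|\le\frac1{10}+\theta<\frac13$ on $\Gamma$. There we take a vector field in the variable $y_0$, tangent to the spheres $|y_0|=\mathrm{const}$ when $|y_0|\ge\frac12$. Patch the two choices by a partition of unity.

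The plane spanned by $\partial_\sigma,\partial_u$ is complementary to $T\Gamma$, and this splitting extends smoothly over the corner. Choose $m$ so that the splitting is orthogonal.

Near the image of the wall $i$ in $B_0$, choose a vector field $E_i$ with $E_ix_i=1$, such that $E_ix_j=0$ near each crossing with a wall $j$. For $i=0,1,4$, take $E_i$ proportional to $\partial_t$ where $s\in[\frac18,\frac14]$ modulo $1$. For $i=2,3$, take $E_i\tau=0$ where $1\le\tau\le3$. Concretely, we make these choices on $\mathbf T$ and extend them from the collars over $S$. In each chart, the arcs involved are slightly prolonged and $E_i$ is cut off on the prolongations.

Let $\zeta_0$ be an even bump function, equal to $1$ near $0$ and nonincreasing on $[0,\infty)$. For small $\eta>0$ put
$$Z^0=\sum_i x_i^2\,\zeta_0(x_i/\eta)\,E_i,$$
pulled back to $B$ and cut off in $3\le|z|\le4$. This vector field satisfies (1) and has $C^1$-norm $O(\eta)$. We have $Z^0g(x_i)=g(x_i)$ near the wall $i$ outside $\{|z|\le4\}$, and $Z^0\Theta=0$ near the corner. By Lemma 2.2 and the formulas for $W_0,W_1$, condition (2) holds near all overlapping pairs.

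Near $I$ the field $Z^0$ is tangent to the diagonal, so $Z^0\sigma=\lambda\sigma$ for a smooth function $\lambda$. Also $Z^0u=0$, because the supports of $Z^0$ and $r$ are disjoint. We have $\lambda=1$ near the corner, and on $I$
$$\lambda=\zeta_0(x/\eta)+\eta^{-1}x^2\zeta_0'(x/\eta),\qquad\text{so}\qquad 0\le1-\lambda\le1+O(\eta).$$
The field $E=\frac12(\sigma\partial_\sigma+u\partial_u)$ satisfies $E(\sigma u)=\sigma u$. If $\varrho$ is the distance to $\Gamma$, then $E=\frac12\varrho\nabla\varrho+O(\varrho^2)$. Set
$$Z=Z^0+Z^1,\qquad Z^1=(1-\lambda)\,\zeta_0(\varrho/\eta')\,E .$$
For small $\eta'$ the support of $Z^1$ avoids the walls, so (1) and (2) hold. Since $\zeta_0$ is nonincreasing,
$$\langle\nabla_\xi Z^1,\xi\rangle\le\big(\tfrac12+O(\eta)+O_\eta(\eta')\big)|\xi|^2 .$$
Taking first $\eta$ and then $\eta'$ small gives (3). ∎

**Lemma 2.5.** *If a triple $(p,p',y)$ with $\pi(p)=\pi(p')$ and $H\le1$ is close enough to a given contact, and $d\Delta F=\nu\,dH$ there for some $\nu\in\mathbf R$, then it is a contact.*

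*Proof.* Near a contact given by a crossing pair, evaluating on $\partial_\sigma$ and $\partial_u$ gives $\sigma=u=0$. Near an overlapping pair where all the $\Delta G_i$ vanish identically, there is nothing to prove.

Near any other overlapping pair we have $r=0$. Evaluating on $Z$ gives $\Delta F=0$. The $y$-derivatives give $(\Delta V_0,\Delta V_1)=\nu\,\partial_yH$, so $\nu\langle\partial_yH,y\rangle=0$. Since $\langle\partial_yH,y\rangle>0$ unless $\partial_yH=0$, we get $\Delta V_0=\Delta V_1=0$. By Lemma 2.2 and the table, $(p,p')$ is linked. If it is a crossing pair, the derivative of (2.1) along $\partial_{x_1}-\partial_{x_2}$ gives $u=0$. ∎

### 2.4. The perturbation

We define a map $w:\Sigma\to\mathbf R^2$. On the bulk, its first component records the time elapsed since the seam, and its second component records the return time.

Choose a $1$-periodic function $\omega(s)$ with $\omega'\le1$, equal to $s$ for $|s|\le\frac1{32}$ and to $0$ for $\frac1{16}\le|s|\le\frac12$. On the bulk, set
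$$w=\big(e^{-t},\ \kappa e^{\omega-\ell}(1+e^{-t})\big). \tag{2.2}$$

Choose a positive function $a(t)$ on $[-1,0]$, equal to $1+e^{-t}$ near $0$, with
$$a'/a<-32|t|\,(1+\max|\omega'|). \tag{2.3}$$
For small $\kappa$ there is a nowhere vanishing map $Q:S\to\mathbf R^2$ with $\partial_\tau|Q|<0$, equal to $(e^{-\tau},0)$ for $\tau\le1$ and to $(0,\kappa e^{\omega}a(\tau-4))$ for $3\le\tau\le4$. Let $\chi_0(\tau)$ decrease from $1$ to $0$ on $[\frac12,1]$, and let $\chi_1(\tau)$ increase from $0$ to $1$ on $[4-\frac1{16},4-\frac1{32}]$. On the seam, set
$$w=e^{-\ell}Q+\chi_0\cdot\big(0,\ \kappa e^{\omega-\ell}(1+e^{-\ell-\tau})\big)+\chi_1\cdot(e^{4-\tau},0). \tag{2.4}$$
This agrees with (2.2) near both ends of the seam.

Let $\vartheta(s)$ be nondecreasing, equal to $0$ for $s\le-\frac18$ and to $1$ for $s\ge-\frac1{16}$. Let $\rho$ be a function of $\ell$ which vanishes for $|z|\le1$ and has positive derivative elsewhere, with $\rho$ and $\rho'$ bounded. Put $c_k=c_*e^{-2k}$. On $\Sigma_k\times\mathbf R^{12}$ define
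$$f=\langle\mu_0,y_0\rangle+\langle\mu_1,y_1\rangle,\qquad \mu_0=(0,0,\chi w,c_k\rho),\qquad \mu_1=\theta\,(0,\vartheta w).$$
The maps $\mu_j$ and their differentials are bounded independently of $k$. The values of $\mu_j$ and those of $V_j$ lie in orthogonal subspaces.

A linked pair is *parallel* if its points have the same $z$, or the same $\ell$ and $t$. In that case $\Delta w=0$ near the pair. All linked pairs in $\{|z|<5\}$ are parallel. To a linked pair we attach the vector field
$$\xi=\begin{cases}\partial_t+\partial_s&\text{if exactly one of the points lies on the wall }1,\\ \partial_t+32\min(t,0)\,\partial_s&\text{if exactly one of the points lies on the wall }4,\\ \partial_t&\text{otherwise.}\end{cases}$$
In the second line, $t$ is the coordinate on the sheet containing the wall $4$.

**Lemma 2.6.** *For small $\kappa$, there are $c,C>0$ such that the following holds on a ball of uniform radius around every linked pair in $\Sigma_k\times\Sigma_l$, $k\le l$.*

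1. *If the pair is not parallel, then $\partial_t|\Delta w|^2$ and $\xi|\Delta w|^2$ are at most $-ce^{-3k}$, and $|d\Delta w|\le C|\Delta w|$.*
2. *If exactly one point lies on the wall $1$, and $s\in[-\frac18,-\frac1{16}]$ modulo $1$, then $\xi|\Delta w|^2\le-|\Delta w|^2$, and $|w|+|dw|\le C|\Delta w|$ on both sheets.*
3. *If the points have different coordinates $s$, then $\vartheta$ vanishes on one of the sheets. On the other, $\partial_t|w|<0$ and $\xi|w|<0$ wherever $\vartheta>0$.*

*Proof.* First suppose that (2.2) applies on both sheets. Then $\Delta t$ and $\Delta\ell$ are integers, and $t\le\ell+1$.

If $\Delta t\neq0$, the quantity $D=|\Delta e^{-t}|$ is at least $(1-e^{-1})e^{-t}$ on both sheets. The second component of $w$ and its differential are $O(\kappa)D$. So the derivative of $|\Delta w|^2$ along $\partial_t$ or $\xi$ is $(-2+O(\kappa^2))D^2$. This gives (1) and (2).

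If $\Delta t=0$ and $\Delta\ell\ne0$, then $|\Delta w|=\kappa e^\omega(1+e^{-t})|\Delta e^{-\ell}|$, and
$$d\log|\Delta w|=(\omega'-1)\,ds-(1+e^t)^{-1}dt .$$
This gives (1) wherever $ds(\xi)\ge0$. In the situation of (2), $\omega'$ is close to $0$ and the smaller value of $\ell$ is close to $t$, so (2) follows too.

Next suppose that (2.4) applies on both sheets with the same $\tau$, and $\Delta\ell\ne0$. This covers all remaining cases of (1). The last term of (2.4) cancels in $\Delta w$, and the first two terms give orthogonal vectors. The norm of the first is $|\Delta e^{-\ell}|\,|Q|$, which decreases in $\tau$ at a uniform logarithmic rate. The norm of the second is nonincreasing in $\tau$, and the second vector and its differential are $O(|\Delta e^{-\ell}|)$. Near the wall $4$ only the first vector is present, and (2.3) gives $\xi\log(e^{-\ell}|Q|)<0$. This proves (1).

In (3), the two values of $s$ differ by a nonzero integer, so one of them is less than $-\frac34$. Neither point lies in $\{x_4>0\}$. On the other hand, $x_4\ge\frac1{16}$ at the points of the seam where $\vartheta\chi_1\ne0$. So the last term of (2.4) is absent wherever $\vartheta>0$ near the pair, and the computations above apply to $|w|$ itself. ∎

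By (1) we also have $|\Delta w|^2\ge c'e^{-3k}$. The last component of $\Delta\mu_0$ contributes $O(c_*^2e^{-4k})$ to $|\Delta\mu_0|^2$ and to its differential. We choose $c_*$ so small that, for non-parallel pairs, this contribution is at most a quarter of each of $|\Delta w|^2$, $-\partial_t|\Delta w|^2$ and $-\xi|\Delta w|^2$, also after evaluating the differential on $\partial_s$ or $\xi$.

### 2.5. Absence of critical points

**Proposition 2.7.** *For small $\theta$, there is $\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$, and let $(p,p')$ be a linked pair of distinct points outside $\{|z|<\frac32\}$. Then the equation*
$$d\Delta(F+\varepsilon f)=\nu\,dH,\qquad\nu\in\mathbf R, \tag{2.5}$$
*has no solution $(\hat p,y)$ with $H\le1$ and with $\hat p$ within distance $\varepsilon_0$ of $p$.*

*Proof.* Otherwise there is a sequence of solutions with $\varepsilon\to0$ and $\operatorname{dist}(\hat p,p)\to0$. Use Lemma 2.2(3), pass to a subsequence, and move the pairs slightly. We may then assume that all the pairs are translates of one linked pair in $\Sigma_4$, and that $\hat p$ converges in this model. The indices $k,l$ may vary along the sequence, but all the estimates below are uniform in them.

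Put $\delta_j=\Delta V_j+\varepsilon\Delta\mu_j$, so that $|\delta_j|^2=|\Delta V_j|^2+\varepsilon^2|\Delta\mu_j|^2$. We have $\Delta\mu_0\ne0$. For non-parallel pairs this follows from Lemma 2.6, and for parallel pairs it holds because $k\ne l$ and $\rho>0$.

The $y$-part of (2.5) reads $\delta_j=\nu\,\partial_{y_j}H$. Thus $\nu\ne0$, and after exchanging $p$ and $p'$ we may assume $\nu>0$. If $\delta_j\ne0$, then $y_j=R_j\delta_j/|\delta_j|$ with $R_j>0$. Outside $\{|z|<3\}$ we have $\frac12\le R_j\le1$.

If $\delta_1=0$ at $\hat p$, then $d\delta_1=0$ there. Indeed, $\Delta\mu_1$ is $\theta\vartheta\Delta w$ or $\pm\theta\vartheta w$, so its zeros are zeros of $\vartheta$. The differential of $\Delta W_1$ vanishes at its zeros except at crossing pairs, where $\Delta\mu_1\ne0$.

Omitting the term $j=1$ when $\delta_1=0$, the remaining part of (2.5) is therefore
$$\sum_jR_j\,d|\delta_j|-d\Delta(r\operatorname{Re}W_0)=\nu\,\partial_sH\,ds. \tag{2.6}$$

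*Step 1: overlapping pairs, except those over the corner with exactly one point on the wall $1$.* Here $\Delta(r\operatorname{Re}W_0)=0$. We claim that
$$\xi|\Delta V_j|^2\le0,\qquad \xi H\ge0 .$$
If exactly one point is on the wall $1$, the only other walls involved are $0$ and $3$. We have $\xi x_1=0$ and $\xi x_0,\xi x_3<0$. If exactly one point is on the wall $4$, the only other walls involved are $0$ and $2$, and $\xi x_4,\xi x_0,\xi x_2\le0$. When that point has $t\le0$, it also has $s\le0$, since otherwise both points would be on the wall $4$. So $\xi H=0$. In the remaining case $\xi=\partial_t$, and $|\Delta V_j|$ involves only $g(x_0),g(x_2),g(x_3)$. At the corner this is the first line of the table. The claim follows.

Suppose that the pair is parallel. Then $ds(\xi)\le0$, $|\Delta\mu_0|=|c_k-c_l|\rho$, and $|\Delta\mu_1|=\theta\vartheta|w|$ on the sheet of smaller index. If $\vartheta>0$ at $\hat p$, Lemma 2.6(3) shows that the left side of (2.6) is negative on $\xi$, a contradiction. If $\vartheta=0$, evaluate on $-\partial_s$ instead. The only nonzero component of $\Delta V_j$ is then $\pm G_4$, which is nondecreasing in $s$ in absolute value. Since $\rho'>0$ and $\partial_sH\le0$, we again have a contradiction.

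Suppose that the pair is not parallel. Lemma 2.6 gives $\xi|\delta_0|<0$. It also gives $\xi|\delta_1|^2\le0$, unless $\xi\vartheta>0$ on one of the sheets. In that case Lemma 2.6(2) applies, and we have
$$|\Delta V_0|=g(x_1),\quad |\Delta V_1|=\theta g(x_1),\quad \xi|\Delta\mu_0|\le-c|\Delta\mu_0|,\quad |\Delta\mu_1|+|\xi\Delta\mu_1|\le C\theta|\Delta\mu_0|,$$
with $c>0$ and $C\ge1$ independent of $\theta$. Hence $|\Delta\mu_1|/|\delta_1|\le C|\Delta\mu_0|/|\delta_0|$, and
$$\sum_jR_j\,\xi|\delta_j|\le\big(-\tfrac c2+C^2\theta\big)\,\varepsilon^2|\Delta\mu_0|^2/|\delta_0|<0$$
for small $\theta$. In both cases (2.6) is contradicted.

*The remaining pairs.* They lie over the corner or over $I$, and they are not parallel. Near them $\partial_sH=0$, and $w$ and $\vartheta w$ depend only on $t$ on each sheet. Since $dt=dx_1+dx_2$ and $ds=dx_2$, Lemma 2.6 and the choice of $c_*$ give
$$\sum_j\frac{R_j\varepsilon^2}{2|\delta_j|}\,d|\Delta\mu_j|^2=-A\big(dx_1+(1+b)\,dx_2\big),\qquad A>0,\quad|b|\le\tfrac14 . \tag{2.7}$$
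Near the corner $r=0$, so (2.6) becomes
$$\sum_j\frac{R_j}{2|\delta_j|}\,d|\Delta V_j|^2=A\big(dx_1+(1+b)\,dx_2\big). \tag{2.8}$$

*Step 2: the corner, types $\{\emptyset,12\}$ and $\{1,2\}$.* Let $P$ be $(g_1-g_2)^2$ or $|g_1+g_2e^{i\varphi}|^2$. We claim that if $g_2\ge g_1$, then
$$\partial_{x_2}P\ge0,\qquad \partial_{x_1}P\le\tfrac12\partial_{x_2}P .$$
This is clear for the first function, and it is clear when $g_1=0$. For the second function, $\cos\varphi$ is nondecreasing for $\Theta\ge0$, so
$$\partial P/\partial g_2\ge2(g_2-g_1),\qquad \partial P/\partial g_1\le2(g_1+g_2\cos\varphi).$$
If $0\le\Theta\le2$, the last expression is nonpositive by the choice of $\varphi$. If $\Theta\ge2$, then $g'(x_1)/g'(x_2)\le e^{-1}$, because $g'/\sqrt g$ is increasing on $(0,\frac14)$. Therefore
$$\frac{\partial_{x_1}P}{\partial_{x_2}P}\le\frac{e^2+1}{e^2-1}\,e^{-1}<\frac12 .$$
This proves the claim, which contradicts (2.8). The case $g_1\ge g_2$ is symmetric.

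*Step 3: the corner, types $\{\emptyset,1\}$ and $\{2,12\}$.* Put $T_j=R_j|\Delta V_j|^2/|\delta_j|$. Let $j_*$ be the index for which the table contains $M$. The $dx_2$-component of (2.8) can only be nonzero if $x_1,x_2>0$ and $|\Theta|\le3$. Thus $x_1/x_2\to1$, and this component gives $A\le CT_{j_*}/x_2^2$. Evaluating (2.8) on $x_1^2\partial_{x_1}+x_2^2\partial_{x_2}$, we get
$$T_0+T_1\le3Ax_2^2\le C_0T_{j_*}, \tag{2.9}$$
where $C_0$ depends only on $\varphi$.

For the types $\{2,12\}$ we have $j_*=1$ and $|\Delta\mu_1|=\theta|\Delta w|$. So $|\delta_1|\ge c\theta|\delta_0|$ and $T_1\le C\theta T_0$, with constants depending only on $\varphi$. Since $T_0>0$, this contradicts (2.9) for small $\theta$.

For the types $\{\emptyset,1\}$ we have $j_*=0$ and $\Delta\mu_1=0$, so $T_1\ge\theta g_1/2$. By Lemma 2.6(1), $A\le C\varepsilon^2|\Delta\mu_0|^2/|\delta_0|\le C|\delta_0|$. The first inequality of (2.9) then gives $|\Delta V_0|\le Cx_2|\delta_0|$, whence $T_0\le Cx_2g_1$. Since $x_2\to0$, this contradicts $T_1\le C_0T_0$.

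*Step 4: crossing pairs.* Change the sign of $\sigma$ if necessary, so that $\Delta F=\sigma u$. Put $J=R_0/|\delta_0|+\theta^2R_1/|\delta_1|$. Along our sequence $\delta_0\to0$, so $J\to\infty$. By (2.7), equation (2.6) reads
$$(J\sigma-r)\,d\sigma=(A+\sigma r')\,dx_1+(A+\sigma r'+Ab)\,dx_2 .$$
The two coefficients of $d\sigma$ have opposite signs and are bounded away from zero. Hence $|A+\sigma r'|\le|b|A\le A/4$. Since $r'\ge0$, it follows that $\sigma<0$ and $A\le C|\sigma|$. Since $r\ge0$, we obtain
$$J|\sigma|\le|J\sigma-r|\le C'A\le CC'|\sigma| .$$
So $J$ is bounded, a contradiction. ∎

## 3. Lagrangian spheres

We fix $n$ as in Theorem B and write $n=2d-1$. Thus $d=64d'$ with $d'\ge4$.

### 3.1. Quadratic maps and frames

For $v\in\mathbf R^d$, set $z_1=v\in\mathbf C^{d/2}$. Given $z_i\in\mathbf C^e$ with $e>0$, define a quadratic map $q_i:\mathbf R^d\to\mathbf C$ and a vector $z_{i+1}$ as follows.

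- If $e$ is even, $4^iq_i$ is the sum of the squares of the coordinates of $z_i$, and $z_{i+1}=\operatorname{Re}z_i\in\mathbf R^e=\mathbf C^{e/2}$.
- If $e$ is odd, $4^iq_i$ is the square of the first coordinate of $z_i$, and $z_{i+1}$ consists of the other coordinates.

The process gives maps $q_1,\dots,q_N$ with $N\le6+2\log_2d'$. We say that $i$ is *active* at $v$ if $|q_i(v)|\ge1$.

**Lemma 3.1.** *The only common zero of the $q_i$ is the origin. At a point where all $|q_i|\le3$, the differentials of the active $q_i$ are jointly surjective.*

*Proof.* If $z_{i+1}=0$, then $4^i|q_i|=|z_i|^2$. The first claim follows by descending induction.

For the last active index $i$, the differential of $q_i$ is onto because $q_i\ne0$. Now let $i<j$ be active. It suffices to show that $dq_i$ is onto on the variations of $z_i$ which fix $z_{i+1}$. This is clear if $e$ is odd. If $e$ is even, write $z_i=a+\sqrt{-1}\,b$. Then
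$$4^i|q_i|<4^j|q_j|\le|a|^2 .$$
If $b$ were a multiple of $a$, we would have $4^i|q_i|\ge|a|^2$. So $a$ and $b$ are independent. Hence the derivative of $|a|^2-|b|^2+2\sqrt{-1}\langle a,b\rangle$ with respect to $b$ is onto. ∎

**Lemma 3.2.** *There are mutually orthogonal orthonormal $12$-frames $\mathbf e_1(v),\dots,\mathbf e_N(v)$ in $\mathbf R^d$, smooth and homogeneous of degree $0$ in $v$. The frame $\mathbf e_1$ is defined for $v\neq0$ and contains $v/|v|$. The others are defined for $z_2\ne0$.*

*Proof.* Since $64$ divides $d$, the Hurwitz–Radon theorem gives $11$ orthonormal vector fields on $S^{d-1}$ (see [Hus94]). Together with $v/|v|$ they form $\mathbf e_1$. Its orthogonal complement has rank $d-12$. The set $\{z_2\neq0\}\subset S^{d-1}$ retracts onto $S^{d/2-1}$, so over it the complement has $d/2-11$ orthonormal sections. Finally, for $d'\ge4$,
$$12(N-1)\le60+24\log_2d'\le32d'-11=d/2-11 . \qquad ∎$$

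The frame $\mathbf e_i$ is defined wherever $i$ is active. For $y\in\mathbf R^d$, let $y^{(i)}\in\mathbf R^{12}$ be the coordinates of its projection in this frame. Let $e_i$ be the vector of $\mathbf e_i$ corresponding to the component $c_k\rho$ of $\mu_0$. We order $\mathbf e_1$ so that $e_1=v/|v|$.

### 3.2. The spheres

Consider the points $(v,p,y)\in\mathbf R^d\times(\Sigma_k)^N\times\mathbf R^d$ with $q_i(v)=\beta(p_i)$ for all $i$. They form a manifold by Lemma 3.1, because $\beta$ is a local diffeomorphism where $|\beta|<2$. On this manifold put
$$\mathbf H=|y|^2+\sum_i\big(H(p_i,y^{(i)})-|y^{(i)}|^2\big),\qquad L_k=\{\mathbf H=1\}.$$
Here and below, the terms with $i$ inactive are taken to be zero. If $y^\perp$ is the component of $y$ orthogonal to the active frames, then
$$\mathbf H=|y^\perp|^2+\sum_{i\text{ active}}H(p_i,y^{(i)}).$$

By Lemma 3.1, the active variables $(p_i,y^{(i)})$, together with $y^\perp$ in a local orthonormal frame, are part of a coordinate system. If $\partial_y\mathbf H=0$ at a point of $L_k$, then $\sum_i\Phi(p_i)=1$, and so $d\mathbf H\ne0$. Thus $L_k$ is a manifold of dimension $2d-1$. It is closed, since $\{\Phi\le1\}\subset\Sigma_k$ is compact and $(q_1,\dots,q_N)$ is proper. The same coordinates give the following fact.

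(∗) *If a function of the form $\sum_{i\ \mathrm{active}}u_i(p_i,y^{(i)})$ has a critical point on $L_k$, then at this point $du_i=\nu\,dH$ and $H(p_i,y^{(i)})\le1$ for every active $i$, for some $\nu\in\mathbf R$.*

**Lemma 3.3.** *The manifold $L_k$ is diffeomorphic to $S^{2d-1}$.*

*Proof.* The map $\beta\circ\pi$ is homotopic to a diffeomorphism $\Sigma_k\to\{|z|<3\}$ whose modulus is an increasing function of $\ell$. The homotopy can be chosen through maps which equal $z$ for $|z|\le2$ and send the rest of $\Sigma_k$ to $\{2\le|z|\le3\}$. At the same time, deform $h(R)$ linearly to $R^2$. The discussion above applies at every stage, so Ehresmann's theorem shows that $L_k$ is diffeomorphic to
$$\Big\{(v,y)\in\mathbf R^{2d}\ \Big|\ |y|^2+\sum_i\Phi(q_i(v))=1\Big\}.$$
Now $\Phi$ is a radial function on $\{|z|<3\}$. It reaches the value $1$, and its radial derivative is positive wherever it is positive. So this hypersurface meets each ray from the origin exactly once, transversally. ∎

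### 3.3. Proof of the main result

Let $L=\bigsqcup_{k\ge4}L_k$ and $L_*=L_4$. Since $\beta$ and $H$ are defined on $B$, the construction of $L_k$ can be repeated with $B$ in place of $\Sigma_k$. This gives a non-Hausdorff Riemannian manifold $\mathbf B$ and a local diffeomorphism $L\to\mathbf B$. Put
$$\mathbf F=\sum_iF(p_i,y^{(i)}).$$
Let $\mathcal R$ consist of the pairs $\big((v,p,y),(v,p',y)\big)$ such that $(p_i,p_i',y^{(i)})$ is a contact for every active $i$. Let $\mathbf Z$ be the vector field which fixes $v$ and $y^\perp$, and acts on each $(p_i,y^{(i)})$ by the field $Z$ of Lemma 2.4. It is tangent to $\mathbf B$ because $Z\beta=ZH=0$.

**Lemma 3.4.** *These data form a branched graph.*

*Proof.* The relation $\mathcal R$ is closed and contained in $\mathcal D$, by the corresponding properties of contacts. It is open in $\mathcal D$ by (∗) and Lemma 2.5. Conditions (2) and (4) of Definition 1.2 follow from Lemmas 2.4(2) and 2.2(3).

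For (3), let $m_i$ be the pullback of $m-|dy|^2$ by $(p_i,y^{(i)})$, where $m$ is the metric of Lemma 2.4. It is defined everywhere, since it equals $|dz|^2$ for $|z|\le2$. Consider on $L_4$ the quadratic form
$$\mathbf m=A\,|dv|^2+|dy|^2+\sum_im_i .$$
On $\ker dv$ it is the restriction of the product of the active copies of $m$ with $|dy^\perp|^2$. The flow of $\mathbf Z$ preserves $v$ and acts factor by factor. So $\mathbf m$ and $2\mathbf m-\mathcal L_{\mathbf Z}\mathbf m$ are positive definite on $\ker dv$. Since $\mathcal L_{\mathbf Z}|dv|^2=0$ and $L_4$ is compact, both forms are positive definite for large $A$. ∎

Let $U=\{v\mid |q_i(v)|<2\text{ for all }i\}$. Over $U$ each $L_k$ is the product $U\times S^{d-1}$, and $\mathbf F=0$. Choose a function $\psi\ge0$ with compact support in $U$, equal to a positive constant where all $|q_i|\le\frac32$. On $L_k$ define
$$\mathbf f=\sum_if(p_i,y^{(i)})+c_k\,\psi(v)\,\langle v,y\rangle .$$

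**Lemma 3.5.** *If $\psi$ is small enough in the $C^1$-norm, the function $\mathbf f$ is separating.*

*Proof.* The differential of $\mathbf f$ is bounded. Over $U$ we have $\mathbf f=c_k\langle\Xi(v),y\rangle$, where
$$\Xi=\psi\,v+\sum_i\rho(q_i)\,e_i,\qquad |\Xi|^2=\big(\psi|v|+\rho(q_1)\big)^2+\sum_{i\ge2}\rho(q_i)^2 .$$
The radial derivative of $|\Xi|^2$ is positive on $U\setminus\{0\}$. This is clear where $\psi$ is a positive constant. Elsewhere some $|q_i|$ lies in $[\frac32,2]$, and its term dominates the contribution of $\psi$. So $\langle\Xi(v),y\rangle$ has no critical point with $v\ne0$. Near $v=0$ it is a nonzero multiple of $\langle v,y\rangle$, which has no critical point either.

Now take a pair of distinct points in $\mathcal R\cap(L_k\times L_l)$, and suppose that $\Delta(\mathbf F+\varepsilon\mathbf f)$ has a critical point close to it. If the critical point lies over $U$, then $k\neq l$ and the function equals $\varepsilon(c_k-c_l)\langle\Xi(v),y\rangle$. This was just excluded.

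Otherwise $\psi$ vanishes near the critical point, and there is an index $i$ such that $p_i$ and $p_i'$ are distinct points of $\Sigma\setminus\{|z|<\frac32\}$. Indeed, if $k\ne l$, take $i$ with $|q_i|\ge2$ at the critical point. If $k=l$, take any $i$ with $p_i\ne p_i'$. By (∗), we obtain a solution of (2.5) near the linked pair $(p_i,p_i')$. Proposition 2.7 excludes this when $\varepsilon$ and the distance to the pair are small, uniformly in the pair. ∎

*Proof of Theorem B.* By Lemmas 3.4 and 3.5, Theorem 1.4 gives a Liouville domain $X$ of dimension $2n$ with $2c_1(X)=0$, and an injective Lagrangian immersion $\bigsqcup_{k\ge4}L_k\to X$. The images of the $L_k$ are embedded and pairwise disjoint. They are spheres by Lemma 3.3. ∎

*Proof of the Corollary.* We use the grading argument of [Sei00], which is also used in [KSW26]. Choose a Dehn twist $\tau_k$ along each $L_k$. Finitely many of the spheres have disjoint neighborhoods, so the classes of the $\tau_k$ commute. Since $2c_1=0$, the spheres can be graded. The lift of $\tau_k$ which is trivial at infinity shifts the grading of $L_k$ by $1-n$ [Sei00, Section 5], and fixes any graded Lagrangian disjoint from its support.

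Suppose that a finite product $\prod\tau_k^{a_k}$ is isotopic to the identity with compact support. Since $L_k$ is simply connected, the induced Lagrangian isotopy is exact. Then $HF^*(L_k,L_k)\cong H^*(S^n;\mathbf Z/2)$ is invariant under a shift by $a_k(1-n)$. This forces $a_k=0$ for every $k$. ∎
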